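\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\ff{\mathfrak{f}}
\def\ep{\epsilon}
\def\D{\Delta}
\def\cD{\overline{\Del}}
\def\Del{\Delta}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}[section]
\newtheorem*{quoted}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\begin{document}

\title{Density theorems for holomorphic foliations on Stein manifolds}
\author{Claude}
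\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonsingular holomorphic foliation on a convex domain of $\C^n$ is a limit of nonsingular holomorphic foliations of $\C^n$, in any dimension and codimension. This solves the Runge approximation problem for holomorphic foliations.

From this density result we derive the holomorphic version of Haefliger's existence theorem: a complex subbundle of the tangent bundle of a Stein manifold is homotopic to the tangent bundle of a holomorphic foliation if and only if its normal bundle comes from a complex Haefliger structure. The complex structure of the manifold is kept fixed. On a Stein threefold every subbundle satisfies the condition.

\noindent {\em 2020 Mathematics Subject Classification. Primary 32M25; Secondary 32E10, 32E30, 32Q56, 57R32.}
\end{abstract}

\maketitle

\section{Introduction}

A nonsingular holomorphic foliation of codimension $q$ on a complex manifold $X$ is a holomorphic subbundle of $TX$, of corank $q$, which satisfies the Frobenius condition. When $X$ is Stein, the Oka--Grauert principle says that every complex subbundle of $TX$ is homotopic to a holomorphic one, and that holomorphic subbundles obey a Runge theorem. This settles the existence and approximation problems for foliations by curves. For leaves of higher dimension, integrability is a system of differential equations, and a general perturbation destroys it.

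The corresponding theory on smooth open manifolds dates from around 1970. R. Bott \cite{Bott} found topological obstructions to integrability. A. Haefliger \cite{H70,H71}, using the transversality theorem of M. Gromov and A. Phillips (see \cite{Gromov}), proved that a plane field is homotopic to a foliation exactly when its normal bundle carries what is now called a Haefliger structure. Three lines of work bear on the holomorphic problem.

The first concerns {\em foliations defined by submersions}. R. Gunning and R. Narasimhan \cite{GN} constructed a function without critical points on every open Riemann surface. F. Forstneri\v c \cite{F03} proved the homotopy principle and the Runge theorem for holomorphic submersions from a Stein manifold $X$ to $\C^q$, $q<\dim X$. He deduced that a subbundle of positive rank is homotopic to a holomorphic foliation if its normal bundle is trivial or, more generally, flat \cite[Corollary 2.9 and Theorem 7.1]{F03}. Other targets with a suitable Runge property are treated in \cite{F04}. All these foliations have a special transverse structure. A general foliation need not be given by a submersion even on a ball, since its leaves may have holonomy.

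The second line obtains geometric structures after {\em shrinking the manifold}, or equivalently after changing its Stein structure; see Forstneri\v c and M. Slapar \cite{FS}, Forstneri\v c \cite{F20}, and L. Giraldo and G. S\'anchez-Arellano \cite{GS}. The solutions live on a thin neighborhood of a totally real skeleton.

The third line is {\em approximation on convex sets}, which is what allows one to pass from such a neighborhood to the whole manifold. For maps into complex manifolds this is the subject of Oka theory; see \cite{book,Ku} and, for recent developments, \cite{ADGWX,K3}. For foliations the approximation problem is \cite[Problem 9.16.8]{book}, and it is recalled as open in \cite[\S 1]{F20}. The theory for maps does not apply to it directly, because the leaf space is not a manifold. Our first result solves this problem (Section \ref{sec:density}, Corollary \ref{cor:A}). Throughout the paper $1\le q<n$, and all foliations are holomorphic, nonsingular and of codimension $q$.

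\begin{thmA}[\bf Density theorem]
Let $\cF$ be a foliation on a neighborhood of a compact convex set $K\subset\C^n$, and let $\ep>0$. Then there are a foliation $\cG$ on $\C^n$ and an injective holomorphic map $\kappa$, defined near $K$ and $\ep$-close to the identity on $K$, such that $\cG=\kappa^*\cF$ near $K$.

In particular, the foliations of $\C^n$ are dense in the space of foliations of any convex domain, for the topology of uniform convergence of tangent planes on compact sets.
\end{thmA}

Observe that the approximation is by conjugation, so it preserves holonomy. This is essential in the proof, since two nearby foliations cannot in general be glued unless they are conjugate. Theorem A leads to a homotopy principle. A {\em formal foliation} on $X$ is a continuous complex Haefliger structure together with an epimorphism from $TX$ onto its normal bundle (see \S\ref{sub:fol}).

\begin{thmB}
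Every formal foliation on a Stein manifold $X$ is homotopic to a holomorphic foliation on $X$. Consequently, a complex subbundle $\xi\subset TX$ of corank $q$ is homotopic to the tangent bundle of a holomorphic foliation if and only if $TX/\xi$ is the normal bundle of a complex Haefliger structure.
\end{thmB}

The theorem holds with approximation on holomorphically convex compact sets (Theorem \ref{th:main}). We do not treat the version with parameters. The criterion is purely topological, and in low dimensions it is always met (Section \ref{sec:three}).

\begin{thmC}
On a Stein manifold of dimension three, every complex subbundle of the tangent bundle is homotopic to the tangent bundle of a holomorphic foliation. This is false in dimension four.
\end{thmC}

Our method is taken from the density theorems for minimal surfaces of A. Alarc\'on, L. Ferrer and F. Mart\'{\i}n \cite[Lemmas 1 and 2]{AFM}. They deform a surface by L\'opez-Ros transformations, whose parameter is a zero-free Runge function close to $1$ on one compact set and close to a prescribed constant on another. They treat the boundary in two rounds: first at finitely many points, and then along the short arcs between them, each in its own adapted coordinates. We use the same two rounds and the same multipliers, but let them act on the {\em domain}, by locally biholomorphic maps. Integrability is then automatic.

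Several other ingredients are borrowed. Compressing a manifold into the region where a structure is given is Gromov's idea \cite{Gromov}. Attaching arcs in order to localize an approximation problem is also done in \cite{AF}. Substituting a Runge approximation of a step function into an entire family of maps is a device of Y. Kusakabe \cite{Ku}. The gluing and the passage of critical levels follow Forstneri\v c \cite{F03,F04}.

\section{Preliminaries}\label{sec:pre}

We fix here the notation and state the known results that will be used. We write $\D(p,r)=\{w\in\C : |w-p|<r\}$, $\D_r=\D(0,r)$ and $\D=\D_1$. A map is {\em \'etale} if it is locally biholomorphic. ``Near $K$'' means on an open neighborhood of $K$. Distances are measured with fixed Hermitian metrics.

\subsection{Foliations background}\label{sub:fol}
A {\em (complex) Haefliger structure} $H$ on a topological space is given by an open cover $\{U_i\}$, continuous maps $f_i:U_i\to\C^q$, and a cocycle of germs of biholomorphisms
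$$g_{ij}^x:(\C^q,f_j(x))\to(\C^q,f_i(x)),\qquad x\in U_i\cap U_j.$$
Locally in $x$, these germs must be represented by a single map $g$ with $f_i=g\circ f_j$. The differentials of the $g_{ij}^x$ define the {\em normal bundle} $\nu(H)$. Haefliger structures can be pulled back by any continuous map \cite{H70,H71}.

\begin{definition}
A formal foliation on a complex manifold $X$ is a pair $\ff=(H,\varphi)$, where $H$ is a Haefliger structure on $X$ and $\varphi:TX\to\nu(H)$ is a continuous $\C$-linear epimorphism. A homotopy of formal foliations is a Haefliger structure on $X\times[0,1]$ with an epimorphism from the pull-back of $TX$ onto its normal bundle.
\end{definition}

The local submersions $f_i$ of a foliation $\cF$, with their differentials, define a formal foliation, also denoted by $\cF$. We call $\ff$ {\em holomorphic} on an open set if it is of this kind there. We need three standard facts.

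\begin{enumerate}[\rm (H1)]
\item A {\em bundle map} over $W\subset X$ is a continuous map $\Phi:TX|_W\to TX$ which sends each fiber onto a fiber by a $\C$-linear isomorphism. If $\Phi$ covers $f$, we put $\Phi^*\ff=(f^*H,\varphi\circ\Phi)$. A path of bundle maps gives a homotopy, and $(d\kappa)^*\cF=\kappa^*\cF$ for \'etale $\kappa$.

\item Let $\ff$ be defined on $X$. A homotopy starting at $\ff$, given near a compact set $A$, agrees near $A$ with a homotopy on all of $X$ starting at $\ff$. Indeed, pull it back by $(x,t)\mapsto(x,\beta(x)t)$, where $\beta$ is a cut-off function.

\item Every Haefliger structure on $X$ has the form $s^*\cF_Y$, where $\cF_Y$ is a foliation on a complex manifold $Y$, and $s:X\to Y$ is continuous, and holomorphic wherever the $f_i$ are. The manifold $Y$ is Haefliger's graph \cite{H70,H71}: small neighborhoods of the graphs of the $f_i$ in $U_i\times\C^q$ are glued by $(x,v)\mapsto(x,g_{ij}^x(v))$. These maps are holomorphic because $g^x_{ij}$ is locally independent of $x$. The plaques of $\cF_Y$ are the sets where $v$ is constant.
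\end{enumerate}

\subsection{Background on Stein manifolds}\label{sub:stein}
Our gluing tool is \cite[Theorem 4.1]{F03}.

\begin{quoted}[Forstneri\v c]
Let $A_1,A_2$ be compact sets in a complex manifold such that $A_1\cup A_2$ has a basis of Stein neighborhoods and $\overline{A_1\setminus A_2}\cap\overline{A_2\setminus A_1}=\emptyset$. Let $\widetilde C$ be a neighborhood of $A_1\cap A_2$. Every injective holomorphic map $\gamma$ which is close enough to the identity on $\widetilde C$ satisfies $\gamma\circ\alpha_1=\alpha_2$ near $A_1\cap A_2$. Here $\alpha_i$ is injective and holomorphic on a neighborhood of $A_i$ independent of $\gamma$, and it tends uniformly to the identity when $\gamma$ does.
\end{quoted}

\begin{quoted}[Anders\'en--Lempert \cite{AL}]
A biholomorphism between convex domains of $\C^n$, $n\ge2$, is a limit of automorphisms of $\C^n$, uniformly on compact sets.
\end{quoted}

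Let $\rho$ be a strongly plurisubharmonic exhaustion of a Stein manifold $X$. After a small perturbation, $\rho$ is a Morse function with at most one critical point on each level, and near each critical point $p$ it has the form
$$\rho=\rho(p)+Q(y',z'')-|x'|^2 .$$
Here $z=(x'+{\rm i}y',z'')\in\C^k\times\C^{n-k}$ are coordinates centered at $p$, and $Q$ is a positive definite quadratic form \cite[\S 6]{F03}. One obtains this form by replacing $\rho$ with its quadratic Taylor polynomial in any chart and making a linear change of variables. So we may assume that $z_1,\ldots,z_n\in\cO(X)$. We call such a $\rho$ {\em normalized}.

Suppose that $\rho(p)=0$. For $c_0>0$ small enough, the totally real disc $D=\{y'=0,\ z''=0,\ |x'|^2\le c_0\}$ in this chart has the following properties; see \cite[Lemma 6.7]{F03}, \cite[Theorem 3.2]{F04} and \cite[Chapter 3]{book}.

\begin{enumerate}[\rm (S1)]
\item There are $t_0\in\,]0,c_0[$ and a smooth strongly plurisubharmonic function $\tau$ on $\{\rho<3c_0\}$, with no critical values in $]0,3c_0[$ and with $\{\tau\le c\}$ compact for $c<3c_0$, such that
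$$\{\rho\le-c_0\}\cup D\subset\{\tau\le0\}\subset\{\rho\le-t_0\}\cup D,\qquad \{\rho\le c_0\}\subset\{\tau\le2c_0\}.$$

\item If $A=\{\rho\le -t\}$ with $0<t<c_0$, then $A\cup D$ has a basis of Stein neighborhoods. A map into a complex manifold which is holomorphic near $A$ and smooth on $D$ can be approximated, uniformly on $A$ and in the $C^1$ sense along $D$, by maps holomorphic near $A\cup D$.
\end{enumerate}

We shall also use Gromov's convex integration theorem \cite[\S 2.4]{Gromov}, \cite[Theorem 18.4.1]{EM}. It says that a formal solution of an open ample differential relation of first order is homotopic to a smooth solution, and that the homotopy can be kept fixed near a closed subpolyhedron near which it is already a solution.

\subsection{Approximate extensions}

\begin{definition}\label{def:E}
Let $U\subset V$ be open sets in a complex $n$-manifold, and let $\cF$ be a foliation on $U$. We write $\cF\in\cE(U,V)$ if the following holds. For all compact sets $K\subset U$, $L\subset V$ and all $\ep>0$, there are a foliation $\cG$ near $K\cup L$ and an \'etale map $\kappa$ near $K$, $\ep$-close to the identity on $K$, such that $\cG=\kappa^*\cF$ near $K$.
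\end{definition}

By enlarging $K$ and using the Cauchy estimates, we may always take $\kappa$ injective and $C^1$-close to the identity on a fixed neighborhood of $K$.

\begin{lemma}\label{lem:rules}
The following rules hold.
\begin{enumerate}[\rm (L\ref{lem:rules}.a)]
\item If $\cF\in\cE(U,V)$, $U'\subset U$ and $U'\subset V'\subset V$, then $\cF\in\cE(U',V')$. If $V$ is a finite disjoint union of open sets, the property can be checked on each of them.

\item Suppose that for all $K,L,\ep$ as in Definition \ref{def:E} there is $\cF'\in\cE(U',V')$, with $K\subset U'$ and $L\subset V'$, such that $\cF'=\kappa^*\cF$ near $K$ for an \'etale map $\kappa$ which is $\ep$-close to the identity on $K$. Then $\cF\in\cE(U,V)$.

\item Let $U_1\subset V_1$ be open, and let $\Psi:U_1\to U$ and $\Psi_\nu:V_1\to V$ be \'etale maps with $\Psi_\nu\to\Psi$ uniformly on compact subsets of $U_1$. If $\cF\in\cE(U,V)$, then $\Psi^*\cF\in\cE(U_1,V_1)$.

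\item Let $V=W_1\cup W_2$ be Stein, with $W_i$ open and $W_1\cap W_2\subset U\subset V$. If $\cF$ is a foliation on $U$ and $\cF\in\cE(U\cap W_i,W_i)$ for $i=1,2$, then $\cF\in\cE(U,V)$.

\item If $\cF$ is a foliation near $x\in\C^n$, then $\cF\in\cE(B,\C^n)$ for some ball $B$ centered at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) is clear. For (b), take $\cG=\kappa'^*\cF'$ near $K$ with $\kappa'$ very close to the identity, and use the map $\kappa\circ\kappa'$.

For (c), let $K\subset U_1$ and $L\subset V_1$ be compact, with $K\subset L$. Choose compact neighborhoods $K'\subset U_1$ of $K$ and $K''\subset U$ of $\Psi(K')$. Fix a large $\nu$, so that $\Psi_\nu(K')\subset K''$. Take $\cG$ near $K''\cup\Psi_\nu(L)$ with $\cG=\kappa^*\cF$ near $K''$. The map $\kappa\circ\Psi_\nu$ is as close to $\Psi$ on $K'$ as we wish. By the inverse function theorem, $\kappa\circ\Psi_\nu=\Psi\circ\kappa_1$ near $K$, with $\kappa_1$ close to the identity. Then $\Psi_\nu^*\cG$ is defined near $L$ and equals $\kappa_1^*\Psi^*\cF$ near $K$.

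For (d), we may assume that $L$ is $\cO(V)$-convex and contains $K$. Let $\beta:V\to[0,1]$ be continuous, with $\beta=0$ off $W_2$ and $\beta=1$ off $W_1$. The sets
$$A_1=L\cap\{\beta\le2/3\}\subset W_1,\qquad A_2=L\cap\{\beta\ge1/3\}\subset W_2$$
satisfy the hypotheses of Forstneri\v c's theorem. Fix a neighborhood $\widetilde C\Subset W_1\cap W_2$ of $A_1\cap A_2$, with closure $C'$. There are foliations $\cG_i$ on fixed neighborhoods of $A_i\cup C'$ such that $\cG_i=\kappa_i^*\cF$ on fixed neighborhoods of $(K\cap A_i)\cup C'$, with $\kappa_i$ arbitrarily close to the identity. Splitting $\kappa_2^{-1}\circ\kappa_1$, we obtain
$$\kappa_1\circ\alpha_1=\kappa_2\circ\alpha_2\quad\text{near }A_1\cap A_2 .$$
Hence the foliations $\alpha_i^*\cG_i$ agree near $A_1\cap A_2$ and define a foliation $\cG$ near $L$. The maps $\kappa_i\circ\alpha_i$ define a map $\kappa$ near $K$, close to the identity, with $\cG=\kappa^*\cF$.

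For (e), write $\cF=\Psi^*\cF_0$ near $x$, where $\Psi$ is a chart and $\cF_0$ is a linear foliation of $\C^n$. If $B$ is small, then $\Psi(B)$ is convex, so $\Psi|_B$ is a limit of automorphisms. Apply (c) with $U=V=\C^n$.
\end{proof}

\section{A Runge type lemma on combs}\label{sec:comb}

The functions of this section will perform the first deformation in both of the next two sections.

Let $E\subset\C$ be a compact convex set with $0$ in its interior, and put $m(w)=\min\{t\ge1 : w\in tE\}$. Let $p_1,\ldots,p_N$, $N\ge3$, divide $\partial E$ into closed arcs $I_1,\ldots,I_N$. The associated {\em comb} is
$$\Lambda=E\cup\bigcup_{j=1}^N\{tp_j : t\ge1\}.$$
We write $S_j$ for the component of $\C\setminus\Lambda$ adjacent to $I_j$, and $d(w)=\dist(w,\Lambda)$. The retraction $w\mapsto w/m(w)$ maps $\overline{S_j}$ onto $I_j$.

\begin{lemma}\label{lem:comb}
Given $R>0$ and $\ep>0$, there are entire functions $\theta$ and $\mu$ such that
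\begin{enumerate}[\rm (L\ref{lem:comb}.a)]
\item $\theta'$ and $\mu$ have no zeros;
\item $|\theta(w)-w/m(w)|<\ep$ and $|\mu(w)-1/m(w)|<\ep$ on $\Lambda\cap\cD_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact set $\Lambda\cap\cD_R$ is star-shaped, and $m=1$ on its interior. By Mergelyan's theorem, the functions $-\log m$ and $-T(m-1)$, $T>0$, are uniform limits of polynomials on this set. Let $\mu$ be the exponential of a polynomial close to $-\log m$.

The integral of $e^{-T(m-1)}$ along the segment $[0,w]$ equals $w$ if $w\in E$. If $w=tp_j$ with $t\ge1$, it equals
$$p_j\Big(1+\frac{1-e^{-T(t-1)}}{T}\Big).$$
So it suffices to take $T$ large and $\theta(w)=\int_0^w e^{h}$, where $h$ is a polynomial close enough to $-T(m-1)$.
\end{proof}

\section{Polydisc Lemma}\label{sec:poly}

This is the main step. The polydisc will be enlarged in one variable at a time. To enlarge it in $w$, we use the room already gained in another variable $\zeta$ to contract a slice $\{w=\text{constant}\}$ into a ball where the foliation is trivial.

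\begin{lemma}\label{lem:poly}
Every foliation on a polydisc $P\subset\C^n$ belongs to $\cE(P,\C^n)$.
\end{lemma}

We deduce the lemma from the following statement. It is important that $\delta$ depends only on $\cF$, and not on the data $K,L,\ep$ of Definition \ref{def:E}.

\begin{claim}\label{cl:k}
Let $0\le k<n$ and $l=n-k-1$, and write points of $\C^n$ as $(z,w,y)\in\C^k\times\C\times\C^l$. If $\cF$ is a foliation near $\cD^k\times\cD\times\{0\}$, then there is $\delta>0$ such that
$$\cF\in\cE\big(\D^k\times\D\times\D_\delta^l,\ \D^k\times\C\times\D_\delta^l\big).$$
\end{claim}

\subsection{Proof of Claim \ref{cl:k}}
We argue by induction on $k$, treating the case $k=0$ along the way. Fix $r>1$ and $\delta_0>0$ such that $\cF$ is defined near $\cD_r^{k+1}\times\cD_{\delta_0}^l$.

\subsubsection{Preparing the deformations}
To each $p\in\partial\D$ we assign a polydisc
$$D_p=\D(p,\delta_p)\times\D^l_{\delta_p},\qquad 0<\delta_p<\min\{\delta_0,r-1\},$$
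in the variables $(w,y)$. If $k=0$, we use (L\ref{lem:rules}.e) to choose it so that
\begin{equation}\label{eq:k0}
\cF\in\cE(D_p,\C^n).
\end{equation}

If $k\ge1$, write $z=(\zeta,z')\in\C\times\C^{k-1}$ and define
$$\lambda(\zeta)=\frac{r-\zeta}{r+c-\zeta},\qquad \Xi(\zeta,z',w,y)=(\zeta,\lambda(\zeta)z',w,y).$$
Here $c>0$ is so small that $|\lambda|>1/r$ on $\cD$. We have $0<|\lambda|<1$ on $\D_r$, so $\Xi$ is \'etale on $\D_r\times\C^{n-1}$.

By (L\ref{lem:rules}.e) there is a ball $B_p$ centered at $(r,0,p,0)$ with $\cF\in\cE(B_p,\C^n)$. Since $\lambda(r)=0$, we can choose $a\in\,]1,r[$, $b\in\,]0,r-a[$ and $\delta_p$, all depending on $p$, such that
\begin{equation}\label{eq:ball}
\Xi\big(\D(a,b)\times\D_r^{k-1}\times D_p\big)\subset B_p .
\end{equation}
The foliation $\Xi^*\cF$ is defined near $\cD_{a+b}\times\cD_r^{k-1}\times\{(p,0)\}$. We rescale $\zeta$ and $z'$ and apply the claim for $k-1$, with $z'$, $\zeta$ and $(w-p,y)$ in the roles of $z$, $w$ and $y$. After decreasing $\delta_p$ we get
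\begin{equation}\label{eq:ind}
\Xi^*\cF\in\cE\big(\D_{a+b}\times\D_r^{k-1}\times D_p,\ \C\times\D_r^{k-1}\times D_p\big).
\end{equation}

In both cases, divide $\partial\D$ into closed arcs $I_1,\ldots,I_N$ of equal length, $N\geq 3$, such that each $I_j$ lies in a disc $\D(p(j),\delta_{p(j)})$. Let $\Lambda$ be the corresponding comb, with $E=\cD$. We shall prove the claim for $\delta=\min_j\delta_{p(j)}$. For $T\subset\C$ we abbreviate
$$[T]=\D^k\times T\times\D_\delta^l .$$

\subsubsection{The first deformation}
Fix $R>1$. Lemma \ref{lem:comb} gives an entire function $\theta$ without critical points, as close to the identity on $\cD$ as we wish, such that
$$\theta(\Lambda\cap\cD_R)\subset\D_r,\qquad \theta(\partial S_j\cap\cD_R)\subset\D(p(j),\delta_{p(j)})\quad\text{for all }j.$$
By compactness, for small $\eta>0$ we have
\begin{equation}\label{eq:eta}
\theta(\D_R\cap\{d<3\eta\})\subset\D_r,\qquad \theta(S_j\cap\D_R\cap\{d<3\eta\})\subset\D(p(j),\delta_{p(j)}).
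\end{equation}
The map $\Theta(z,w,y)=(z,\theta(w),y)$ is \'etale on $\C^n$, and $\Theta^*\cF$ is a foliation on $[\D_R\cap\{d<\eta\}]$.

We also take $\eta$ so small that each level set $\{d=t\}$, $0<t\le2\eta$, consists of $N$ unbounded curves, each made of a circular arc and two half-lines. Then the compact set $\cD_R\setminus\{\eta<d<2\eta\}$ has connected complement. Runge's theorem provides polynomials $\chi_\nu$ such that, uniformly,
\begin{equation}\label{eq:chi}
\chi_\nu\to0\ \text{ on }\cD_R\cap\{d\le\eta\},\qquad \chi_\nu\to1\ \text{ on }\cD_R\cap\{d\ge2\eta\}.
\end{equation}

\subsubsection{The second deformation}
We now fill the gaps between the teeth of the comb. Fix $j$, and put $p=p(j)$, $S=S_j\cap\D_R$ and
$$T_0=S\cap\{d<\eta\},\quad T=S\cap\{d<3\eta\},\quad T'=S\cap\{d>2\eta\},\quad T_1=T\cap T'.$$

\begin{claim}\label{cl:gap}
$\Theta^*\cF\in\cE([T_0],[S])$.
\end{claim}

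\begin{proof}
If $k=0$, then $\Theta([T_0])\subset D_p$. The claim follows from \eqref{eq:k0} and (L\ref{lem:rules}.c), applied to the constant sequence $\Theta$.

Let $k\ge1$. For an entire function $\chi$ define $\Psi_\chi:[\C]\to\C^n$ by
$$\Psi_\chi(\zeta,z',w,y)=\Big(b^{\chi(w)}\zeta+a\chi(w),\ \frac{z'}{\lambda(\zeta)},\ \theta(w),\ y\Big).$$
Its Jacobian determinant is $b^{\chi(w)}\lambda(\zeta)^{1-k}\theta'(w)$, so it is \'etale for every $\chi$. By \eqref{eq:eta} and the choice of $c$,
\begin{equation}\label{eq:range}
\Psi_\chi([T])\subset\C\times\D_r^{k-1}\times D_p .
\end{equation}
For the constants $\chi=0$ and $\chi=1$, the first component takes values in $\D$ and in $\D(a,b)$, respectively. Both discs lie in $\D_{a+b}$.

Let $U=[T_0]\cup[T_1]$, a disjoint union. Define $\Psi=\Psi_0$ on $[T_0]$ and $\Psi=\Psi_1$ on $[T_1]$, and consider the foliation $\cF'=\Psi^*\Xi^*\cF$ on $U$. Since $\Xi\circ\Psi_0=\Theta$, we have $\cF'=\Theta^*\cF$ on $[T_0]$. By \eqref{eq:chi}, $\Psi_{\chi_\nu}\to\Psi$ on $U$. Therefore \eqref{eq:ind}, \eqref{eq:range} and (L\ref{lem:rules}.c) give
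\begin{equation}\label{eq:one}
\cF'\in\cE(U,[T]).
\end{equation}

On the other hand, $\Xi\circ\Psi_1$ is defined and \'etale on all of $[\C]$, and it maps $[T_1]$ into $B_p$ by \eqref{eq:ball}. As $\cF\in\cE(B_p,\C^n)$, rule (L\ref{lem:rules}.c) gives
\begin{equation}\label{eq:two}
\cF'\in\cE([T_1],[T']).
\end{equation}

The set $[S]=[T]\cup[T']$ is Stein, being a product of planar open sets, and $[T]\cap[T']=U\cap[T']=[T_1]$. From \eqref{eq:one}, \eqref{eq:two} and (L\ref{lem:rules}.d) we get $\cF'\in\cE(U,[S])$. It remains to restrict to $[T_0]$.
\end{proof}

Now apply (L\ref{lem:rules}.d) to $V=[\D_R]$, with $U=W_1=[\D_R\cap\{d<\eta\}]$ and $W_2=[\D_R\setminus\Lambda]$. The hypothesis on $W_1$ is trivial. The set $W_2$ is the disjoint union of the sets $[S_j\cap\D_R]$, so the hypothesis on $W_2$ is Claim \ref{cl:gap}. It follows that $\Theta^*\cF\in\cE([\D],[\D_R])$. Since $R$ is arbitrary and $\Theta$ is arbitrarily close to the identity on $[\D]$, rule (L\ref{lem:rules}.b) yields $\cF\in\cE([\D],[\C])$. This proves Claim \ref{cl:k}. \qed

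\subsection{Proof of Lemma \ref{lem:poly}}
For $k=n-1$ there are no variables $y$. Claim \ref{cl:k}, applied on a slightly larger polydisc, then says the following. Given a foliation near a closed polydisc $Q$, and given the polydisc $Q'$ obtained by enlarging one radius of $Q$, there is a foliation near $Q'$ which near $Q$ is the pull-back of the given one by a map arbitrarily close to the identity.

Start with a closed polydisc in $P$ which contains $K$. Enlarge its $n$ radii in turn until it contains $L$, and compose the $n$ maps. \qed

\section{Convexity Lemma}\label{sec:convex}

A convex set cannot in general be approximated by polydiscs. We approximate it by a polytope and remove the faces one by one, again by means of a comb.

\begin{lemma}\label{lem:convex}
Every foliation on a convex open set $G\subset\C^n$ belongs to $\cE(G,\C^n)$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:convex}}
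We prove the following assertion by induction on $k=0,\ldots,n$.
\begin{itemize}
\item[(P$_k$)] If $G\subset\C^k$ is open and convex and $P\subset\C^{n-k}$ is a polydisc, then every foliation on $G\times P$ belongs to $\cE(G\times P,\C^n)$.
\end{itemize}
Assertion (P$_0$) is Lemma \ref{lem:poly}, and (P$_n$) is what we want. Assume (P$_{k-1}$).

\begin{claim}\label{cl:face}
Let $G_1\subset\C^k$ be a bounded convex open set containing $0$, let $\ell\neq0$ be a complex linear form on $\C^k$, and put $G=G_1\cap\{\re\ell<1\}$. If $\cF$ is a foliation near $\overline G\times\overline P$, then $\cF\in\cE(G\times P,G_1\times P)$.
\end{claim}

\begin{proof}
Use linear coordinates $(z,w,y)\in\C^{k-1}\times\C\times\C^{n-k}$ with $w=\ell$. Take $R>1$ with $|w|<R$ on $\overline{G_1}$, and let $E=\cD_R\cap\{\re w\le1\}$. Put $Z=\overline G\times\overline P$ and $V=G_1\times P$.

A nonempty slice $Z\cap\{w=p\}$ has a basis of neighborhoods, each of which is the product of a convex open set in $\C^{k-1}$ and a polydisc in $\C^{n-k+1}$. By (P$_{k-1}$) and compactness, we can divide $\partial E$ into arcs $I_j$ and find open sets $O_j$, possibly empty, such that
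$$Z\cap\{w\in I_j\}\subset O_j,\qquad \cF\in\cE(O_j,\C^n).$$
Let $\Lambda$ be the corresponding comb. Since $G_1$ is convex and contains $0$, the map
$$\Pi(z,w,y)=\big(z/m(w),\,w/m(w),\,y\big)$$
retracts $\overline V$ onto $Z$. It sends $\overline V\cap\{w\in\overline{S_j}\}$ into $O_j$.

With the functions of Lemma \ref{lem:comb}, the map $\Theta(z,w,y)=(\mu(w)z,\theta(w),y)$ is \'etale on $\C^n$, and it is arbitrarily close to $\Pi$ on $\overline V\cap\{w\in\Lambda\}$. Fix $\Theta$, and then set $U=V\cap\{d(w)<\eta\}$ with $\eta$ small. By compactness, $\Theta$ maps $U$ into the domain of $\cF$, and it maps $U\cap\{w\in S_j\}$ into $O_j$. Rule (L\ref{lem:rules}.c) gives
$$\Theta^*\cF\in\cE\big(U\cap\{w\in S_j\},\ V\cap\{w\in S_j\}\big)\quad\text{for all }j.$$
Rule (L\ref{lem:rules}.d), with $W_1=U$ and $W_2=V\cap\{w\notin\Lambda\}$, shows that $\Theta^*\cF\in\cE(U,V)$. As $\Theta$ is close to the identity on $Z$, the claim follows from (L\ref{lem:rules}.b).
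\end{proof}

To prove (P$_k$), we may assume that $0\in G$ and that $P$ is centered at $0$. Since $G$ is exhausted by polytopes, it suffices to consider sets
$$G=Q\cap\{\re\ell_1<1\}\cap\cdots\cap\{\re\ell_M<1\},$$
where $Q$ is a polydisc centered at $0$. We use induction on $M$. The case $M=0$ is Lemma \ref{lem:poly}.

For $M\ge1$, let $G_1$ be obtained by omitting the last inequality. Given a compact set $K\subset G\times P$, choose $t<1$ with $K\subset t^2(G\times P)$. Claim \ref{cl:face}, applied to $t(G\times P)$, gives a foliation $\cF'$ on $t^2(G_1\times P)$ with $\cF'=\kappa^*\cF$ near $K$ and $\kappa$ arbitrarily close to the identity. By induction, $\cF'\in\cE(t^2(G_1\times P),\C^n)$. Rule (L\ref{lem:rules}.b) finishes the proof. \qed

\section{Extension Lemmas on Stein manifolds}\label{sec:stein}

In this section $X$ is a Stein manifold of dimension $n$. We show how to enlarge the region where a formal foliation is holomorphic, first between critical levels and then across one. The following notion controls the homotopies.

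\begin{definition}
Let $\ff$ be a formal foliation on $X$ which equals a foliation $\cF$ near a compact set $K$. A $(K,\ep)$-deformation of $\ff$ is a homotopy on $X$, starting at $\ff$, which near $K$ has the form $\Phi_t^*\cF$. Here $\Phi_t$ is a path of bundle maps at distance less than $\ep$ from $\Id$ over $K$, with $\Phi_0=\Id$ and $\Phi_1=d\kappa$ for an \'etale map $\kappa$.
\end{definition}

\begin{remark}\label{re:compose}
Suppose that a $(K,\ep)$-deformation is followed by a $(K',\ep')$-deformation $\Phi'_t$, where $K\subset K'$ and $\ep'$ is small enough in terms of the first deformation. The result is a $(K,\ep)$-deformation, since near $K$ its second part is $(d\kappa\circ\Phi_t')^*\cF$.
\end{remark}

\begin{lemma}\label{lem:regular}
Let $\tau$ be a smooth strongly plurisubharmonic function on an open subset of $X$, and let $a<b<b'$. Assume that $\{\tau\le b'\}$ is compact and that $[a,b']$ contains no critical value. If $\ff$ is holomorphic near $A=\{\tau\le a\}$, then for every $\ep>0$ it has an $(A,\ep)$-deformation whose end is holomorphic near $\{\tau\le b\}$.
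\end{lemma}

\begin{lemma}\label{lem:handle}
With the notation of {\rm (S1)}, let $K=\{\rho\le-c_0\}$ and $A=\{\rho\le-t_0\}$. If $\ff$ is holomorphic near $A$, then for every $\ep>0$ it has a $(K,\ep)$-deformation whose end is holomorphic near $A\cup D$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:regular}}
Let $\cF$ be the foliation defined by $\ff$ near $A$.

\begin{claim}\label{cl:bumps}
There is a foliation $\cG$ near $\{\tau\le b\}$ such that $\cG=\kappa^*\cF$ near $A$, with $\kappa$ arbitrarily $C^1$-close to the identity on $A$.
\end{claim}

\begin{proof}
At a regular point of $\tau$, take its Levi polynomial as one of the coordinates. The real Hessian of $\tau$ at that point is then positive definite. Hence we can cover $\{a\le\tau\le b\}$ by coordinate balls $B_1,\ldots,B_M$ on whose closures $\tau$ has positive definite real Hessian. Take smooth functions $\beta_i\ge0$ with compact support in $B_i$, whose sum is at most $1$ and equals $1$ on $\{a\le\tau\le b\}$. Put
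$$\eta=(b-a)/N,\qquad \tau_i=\tau-\eta(\beta_1+\cdots+\beta_i),\quad i=0,\ldots,M.$$
For a large integer $N$, every $\tau_i$ is strongly plurisubharmonic, and convex on every $B_j$. For $c\in[a,b-\eta]$ we have $\{\tau_0\le c\}=\{\tau\le c\}$ and $\{\tau_M\le c\}=\{\tau\le c+\eta\}$.

Let $\cF'$ be any foliation near $\{\tau_{i-1}\le c\}$. For $c'$ slightly larger than $c$, it is defined on $U=\{\tau_{i-1}<c'\}$, and $V=\{\tau_i<c'\}$ is Stein. Moreover $V=U\cup(V\cap B_i)$, and $U\cap B_i$ is convex or empty. By Lemma \ref{lem:convex}, $\cF'\in\cE(U\cap B_i,V\cap B_i)$; in the empty case one uses a linear foliation of $B_i$. Rule (L\ref{lem:rules}.d) gives $\cF'\in\cE(U,V)$. Thus we can pass from $\{\tau_{i-1}\le c\}$ to $\{\tau_i\le c\}$ with a map arbitrarily close to the identity. The claim follows after $NM$ such steps.
\end{proof}

Join $\Id$ to $d\kappa$ near $A$ by a short path of bundle maps, and apply (H2). We get an $(A,\ep)$-deformation of $\ff$ whose end $\ff_1$ equals $\cG$ near $A'=\{\tau\le a'\}$, for some $a'\in\,]a,b[$.

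Let $W=\{\tau<b''\}$, where $b''\in\,]b,b'[$ is such that $\cG$ is defined on $W$. The gradient flow of $\tau$ gives a strong deformation retraction of $W$ onto $A'$. Parallel transport for a Hermitian connection covers it by bundle maps $R_t$, with $R_0=\Id$ and $R_t=\Id$ over $A'$. Since $R_1^*\ff_1=R_1^*\cG$, the homotopy $R_t^*\ff_1$ followed by $R_{1-t}^*\cG$ joins $\ff_1$ to $\cG$ on $W$. It is constant near $A$. One more application of (H2) proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:handle}}
Let $\ff=(H,\varphi)$. Choose sublevel sets $A_1$, $A_2$ of $\rho$, at negative levels, such that $A\subset\operatorname{Int}A_1$, $A_1\subset\operatorname{Int}A_2$, and $\ff$ equals a foliation $\cF$ near $A_2$. Write $H=s^*\cF_Y$ as in (H3).

Let $\cR$ be the space of triples $(x,y,L)$, where $L:T_xX\to T_yY$ is $\C$-linear and transverse to $\cF_Y$. It is open in the bundle of holomorphic $1$-jets. Sections of $\cR\to X$ define formal foliations, and homotopies of sections define homotopies. Lifting $\varphi$ to $TY$ with a partition of unity, we see that $\ff$ is defined by a section $\sigma$ which equals the jet $j^1s$ near $A_2$.

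\subsubsection{The deformation along the disc}
Over $D$, a section of $\cR$ consists of a map $s_0:D\to Y$ and vector fields $v_j=L(\partial/\partial z_j)$, $j=1,\ldots,n$, along $s_0$ which span the normal bundle of $\cF_Y$ over $\C$. Consider maps $(s_0,v_{k+1},\ldots,v_n)$ from $D$ to the Whitney sum of $n-k$ copies of $TY$. We impose on them the open differential relation that
$$\partial s_0/\partial x_1,\ \ldots,\ \partial s_0/\partial x_k,\ v_{k+1},\ \ldots,\ v_n$$
span this normal bundle.

Fix the value of such a map at a point, and its derivative on a real hyperplane. The admissible derivatives in the remaining direction form the empty set, the whole space, or the complement of a subspace of real codimension two. So the relation is ample. By convex integration, $\sigma|_{A_2\cup D}$ is homotopic, relative to a neighborhood of $A_2$, to a section $\sigma_0$ which is smooth on $D$ and satisfies $v_j=\partial s_0/\partial x_j$ for $j\le k$. (For $k=0$ there is nothing to do.)

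\subsubsection{Holomorphic approximation}
By (S2) there is a map $s_1$, holomorphic on a Stein neighborhood of $A_2\cup D$, which is close to $s$ on $A_2$ and $C^1$-close to $s_0$ along $D$. Then $j^1s_1$ is close to $\sigma$ on a fixed neighborhood of $A_1$. We still have to correct the derivatives $\partial s_1/\partial z_j$, $j>k$, along $D$.

The graph of $s_1$ has a Stein neighborhood in $X\times Y$ \cite{Siu}. Composing the flows of finitely many vertical vector fields on it, we get a holomorphic map $F(x,u)\in Y$, defined for $x$ near $A_2\cup D$ and small $u\in\C^N$, such that $F(x,0)=s_1(x)$ and $\partial_uF(x,0)$ is onto. Hence there are smooth maps $u_j:D\to\C^N$, $j>k$, vanishing near $A_1$, such that
$$\partial s_1/\partial z_j+\partial_uF(\cdot,0)\,u_j$$
is close to $v_j$ on $D$. Extend $u_j$ by zero near $A_1$, approximate it on $A_1\cup D$ by a holomorphic map $\widetilde u_j$ using (S2), and put
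$$s'(x)=F\Big(x,\ \sum_{j>k}z_j(x)\,\widetilde u_j(x)\Big).$$
Recall that $z_j\in\cO(X)$. The sum vanishes on $D$ and is arbitrarily small on $A_1$. So $s'$ is holomorphic near $A\cup D$, and $j^1s'$ is as close to $\sigma_0$ on $A\cup D$ as we wish.

Since $\cR$ is open, we obtain a homotopy $\sigma^t=(s^t,L^t)$ of sections of $\cR$ over $A\cup D$, from $\sigma$ to $j^1s'$, which stays arbitrarily close to $\sigma$ over $A$. It extends to a neighborhood of $A\cup D$ with the same ends. By (H2) it gives a homotopy of $\ff$ on $X$, whose end is the foliation $s'^*\cF_Y$ near $A\cup D$.

\subsubsection{The form of the homotopy near $K$}
On a Stein neighborhood of $A$, choose a holomorphic complement $\mathcal N$ of $T\cF$ in $TX$. Choose also a holomorphic map $e$ from a neighborhood of the zero section of $TX$ to $X$, with $e(0_x)=x$ and with fiber derivative the identity. Such a map is obtained from an embedding of $X$ in Euclidean space and a holomorphic neighborhood retraction.

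Let $y$ be close to $s(x)$. As $s$ is transverse to $\cF_Y$, there is a unique small $v\in\mathcal N_x$ such that $s(e(v))$ lies in the plaque through $y$. Put $\pi(x,y)=e(v)$. By the implicit function theorem, $\pi$ is holomorphic near the graph of $s|_A$. It satisfies $\pi(x,s(x))=x$, and $\pi^*\cF$ is the pull-back of $\cF_Y$ by the projection $X\times Y\to Y$.

Therefore, over the interior of $A$, the section $\sigma^t$ defines the formal foliation $\Phi_t^*\cF$, where
$$\Phi_t(v)=d\pi_{(x,s^t(x))}(v,L^tv),\qquad v\in T_xX .$$
These bundle maps are close to $\Phi_0=\Id$, and $\Phi_1=d\kappa$ for $\kappa(x)=\pi(x,s'(x))$. So our homotopy is a $(K,\ep)$-deformation. \qed

\section{Density theorems for holomorphic foliations}\label{sec:density}

Theorems A and B are consequences of the following statement, in which $K$ may be empty.

\begin{theorem}\label{th:main}
Let $X$ be a Stein manifold, $K\subset X$ a compact $\cO(X)$-convex set, and $\ff$ a formal foliation on $X$ which equals a foliation $\cF$ near $K$. Then for any $\ep>0$ there is a foliation $\cG$ on $X$ such that:
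\begin{enumerate}[\rm (a)]
\item $\cG=\kappa^*\cF$ near $K$, where $\kappa$ is injective, holomorphic and $\ep$-close to the identity on $K$ in the $C^1$ sense;
\item $\cG$ is homotopic to $\ff$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a normalized exhaustion $\rho$ and regular values $a_0<a_1<\cdots$ tending to infinity, and put $K_j=\{\rho\le a_j\}$. Since $K$ is $\cO(X)$-convex, we can arrange that $K\subset\operatorname{Int}K_0$ and that $\ff=\cF$ near $K_0$.

A formal foliation which is holomorphic near $K_j$ has, for every $\ep_j>0$, a $(K_j,\ep_j)$-deformation whose end is holomorphic near $K_{j+1}$. Indeed, between critical levels we use Lemma \ref{lem:regular}. To cross a critical level, which we may call $\rho=0$, we take $c_0$ small and proceed in three steps.
\begin{itemize}
\item Lemma \ref{lem:regular} takes us to $\{\rho\le-t_0\}$.
\item Lemma \ref{lem:handle} takes us to a neighborhood of $\{\rho\le-t_0\}\cup D$. By (S1), it contains $\{\tau\le c\}$ for some small $c>0$.
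\item Lemma \ref{lem:regular}, applied to $\tau$, takes us to $\{\tau\le2c_0\}\supset\{\rho\le c_0\}$.
\end{itemize}
These finitely many deformations are composed by Remark \ref{re:compose}.

We thus construct recursively formal foliations $\ff_0=\ff,\ff_1,\ldots$, where $\ff_j$ equals a foliation $\cF_j$ near $K_j$. They are joined by $(K_j,\ep_j)$-deformations, with bundle maps $\Phi_{j,t}$ ending at $d\kappa_j$. Put $\kappa_{j,m}=\kappa_j\circ\cdots\circ\kappa_m$. At the $m$-th step we choose $\ep_m$ so small that:
\begin{enumerate}[(A$_m$)]
\item every fiberwise linear map which is $2\ep_m$-close to $\Id$ over $K_m$ is a bundle map into the region where $\ff_m=\cF_m$; if $m\ge1$, it also sends $K_{m-1}$ into the region where $\cF_m=\kappa_{m-1}^*\cF_{m-1}$;
\item for $j<m$ and all $t$, the map $d\kappa_{j,m-1}\circ\Phi_{m,t}$ is defined near $K_j$, pulls $\cF_j$ back to $\Phi_{m,t}^*\cF_m$ there, and is $2^{-m}\ep_j$-close to $d\kappa_{j,m-1}$ over $K_j$.
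\end{enumerate}

By (B$_m$), the maps $\kappa_{j,m}$ converge in the $C^1$ sense on $K_j$ to a map $\kappa_{j,\infty}$ which is $2\ep_j$-close to the identity. It is \'etale on $\operatorname{Int}K_j$ by (A$_j$). Since $\cF_{m+1}=\kappa_{j,m}^*\cF_j$ near $K_j$, the foliations $\cF_m$ converge on compact sets to a foliation $\cG$ on $X$, and
$$\cG=\kappa_{j,\infty}^*\cF_j\quad\text{on }\operatorname{Int}K_j .$$
For $j=0$ and $\ep_0$ small, this gives (a).

To prove (b), place the $m$-th deformation on the time interval $[1-2^{-m},1-2^{-m-1}]$. This defines a homotopy on $X\times[0,1[$. On $\operatorname{Int}K_j\times\,]1-2^{-j},1[$ it is the pull-back of $\cF_j$ by a path of bundle maps. By (B$_m$), that path extends continuously to $t=1$, with value $d\kappa_{j,\infty}$. So the homotopy extends to $t=1$ over $\operatorname{Int}K_j$, and it ends at $\cG$. For $t$ close to $1$, the path for $j$ is the composition of $d\kappa_j$ with the path for $j+1$. Hence the identity $\kappa_j^*\cF_j=\cF_{j+1}$ identifies the two extensions, and we obtain a homotopy on $X\times[0,1]$.
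\end{proof}

\begin{corollary}\label{cor:A}
Theorems A and B hold.
\end{corollary}

\begin{proof}
Let $\cF$ and $K$ be as in Theorem A. Take a compact convex neighborhood $K'$ of $K$ in the domain of $\cF$, and a retraction $f:\C^n\to K'$. The pull-back of $\cF$ by the bundle map $(x,v)\mapsto(f(x),v)$ is a formal foliation on $\C^n$ which equals $\cF$ near $K$. So Theorem \ref{th:main} applies.

The first part of Theorem B is the case $K=\emptyset$. If $TX/\xi\cong\nu(H)$, then the quotient map defines a formal foliation $(H,\varphi)$ with $\ker\varphi=\xi$. Along a homotopy from it to a foliation $\cG$, the kernels of the epimorphisms join $\xi$ to $T\cG$. The converse is immediate.
\end{proof}

\begin{remark}
Lemmas \ref{lem:rules}--\ref{lem:convex} use only three properties of foliations: they can be pulled back by \'etale maps, they can be patched, and they are locally isomorphic to a model defined on all of $\C^n$. The construction of the maps $\kappa_{j,\infty}$, with convex sets $K_j$, uses nothing more. By the normal forms of Darboux, Weinstein and Engel, Theorem A therefore holds as well for holomorphic symplectic forms, Poisson structures of constant rank, and Engel structures.
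\end{remark}

\section{The construction of foliations on Stein threefolds}\label{sec:three}

We finish by checking the criterion of Theorem B in low dimensions. A Stein manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$, so Theorem C is contained in the next result. The topological input is known (compare \cite{HS}), and we include a direct argument.

\begin{theorem}
Let $X$ be a Stein manifold with the homotopy type of a CW complex of dimension at most three. Then every complex subbundle $\xi\subset TX$ is homotopic to the tangent bundle of a holomorphic foliation. The conclusion fails for some hyperplane subbundle on a Stein manifold of dimension four.
\end{theorem}

\begin{proof}
We first find a Haefliger structure of codimension one on the sphere $S^2$ whose normal bundle has degree one. Let $Z$ be the blow-up of $\C^2$ at the origin. The vector field $x\partial_x+2y\partial_y$ lifts to $Z$. It equals $x\partial_x+t\partial_t$ in the chart $(x,t=y/x)$, and $-s\partial_s+2y\partial_y$ in the chart $(s=x/y,y)$. So the lift has exactly two zeros. On their complement $Y$ it defines a foliation $\cF_Y$ with trivial tangent bundle, whose normal bundle therefore has first Chern class $c_1(TZ)|_Y$. By adjunction, $c_1(TZ)$ takes the value $1$ on the exceptional sphere. A small perturbation of this sphere gives a map $g:S^2\to Y$, and $g^*\cF_Y$ is the required structure.

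Let $\xi$ have corank $q$; the cases $q=0$ and $q=n$ are trivial. Over a complex of dimension at most three, $TX/\xi$ splits as the sum of a line bundle $L$ and a trivial bundle of rank $q-1$. The $3$-skeleton of $\CP^\infty$ is $S^2$, so $L$ is the pull-back of the bundle of degree one by some map $f:X\to S^2$. Consider on $Y\times\C^{q-1}$ the foliation whose leaves are those of $\cF_Y$ in the slices $Y\times\{v\}$. Its pull-back by $(g\circ f,0)$ is a Haefliger structure with normal bundle $TX/\xi$, and Theorem B applies.

For the last assertion, let
$$X=\{([a],[b])\in\CP^2\times\CP^2 : a_0b_0+a_1b_1+a_2b_2\ne0\}.$$
This is the complement of an ample divisor, hence a Stein fourfold. The first projection is a fiber bundle with fiber $\C^2$, so it is a homotopy equivalence. Let $L$ be the pull-back of the hyperplane bundle. Then $c_1(L)^2\ne0$ in $H^4(X;\C)$. The bundle $\operatorname{Hom}(TX,L)$ has real rank $8>4$, so it has a section without zeros. Its kernel is a hyperplane subbundle $\xi$ with $TX/\xi\cong L$. By Bott's vanishing theorem \cite{Bott}, the normal bundle of a holomorphic foliation of codimension one has $c_1^2=0$ in complex cohomology. Hence $\xi$ is not homotopic to a foliation.
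\end{proof}

\end{document}
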